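\documentclass[a4paper,12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{itemsep=0pt,topsep=4pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\BB}{\mathcal B}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Hodge theory for singular and irrational tropical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
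\maketitle

\begin{abstract}
\noindent
We prove the $d'd''$-lemma, Hodge symmetry, hard Lefschetz and the Hodge--Riemann relations for all compact K\"ahler tropical manifolds, and for a class of singular tropical varieties that contains the complete intersections. No rationality is assumed. In the absence of points of higher sedentarity, a connected compact tropical manifold is automatically K\"ahler if its diagonal has non-zero self-intersection. As an application, we obtain a Riemann hypothesis for the trace side of the tropical Lefschetz--Hopf formula.
\end{abstract}

\section{Introduction}

In \cite{RauPH,RauLH}, Rau compares the stable fixed points of a tropical endomorphism with an alternating sum of traces on tropical homology. He shows that the two counts agree for the identity, for curves and tori, and for matroidal automorphisms. In algebraic geometry, a trace formula owes much of its use to Hodge theory, which controls the eigenvalues. Our main result is a Hodge theory for compact tropical varieties that needs neither smoothness nor rational edge lengths.

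\begin{theorem}\label{thm:main}
Let $X$ be a compact triangulated tropical variety of dimension $n$.
\begin{enumerate}[label=(\alph*)]
\item The spaces $H^{p,q}_\delta(X)$ are finite-dimensional, and integration gives a perfect pairing between $H^{p,q}_\delta(X)$ and $H^{n-p,n-q}_\delta(X)$. If $X$ is smooth, $H^{p,q}_\delta(X)$ is the tropical cohomology group $H^{p,q}(X)$.
\item Let $\omega$ be a K\"ahler form such that $(X,\omega)$ is locally Hodge--Riemann. Then the following statements hold.
\begin{enumerate}[label=(\roman*)]
\item A $\delta$-form which is $d'$-closed and $d''$-exact is $d'd''$-exact. If $X$ is smooth, the same is true for smooth superforms.
\item For $p\ge q$, the map $N^{p-q}\colon H^{p,q}_\delta(X)\to H^{q,p}_\delta(X)$ is bijective.
\item For $k=p+q\le n$, the map $\omega^{n-k}\colon H^{p,q}_\delta(X)\to H^{n-q,n-p}_\delta(X)$ is bijective.
\item For $k=p+q\le n$ and $0\ne\alpha\in H^{p,q}_\delta(X)$ with $\omega^{n-k+1}\alpha=0$, we have
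\[
(-1)^{k(k-1)/2}\int_X \alpha\cdot J\alpha\cdot\omega^{n-k}>0 .
\]
\end{enumerate}
\item The pair $(X,\omega)$ is locally Hodge--Riemann whenever $X$ is smooth. The same holds if $X$ is a complete intersection, with arbitrary singularities, in a smooth K\"ahler variety from which $\omega$ is restricted.
\end{enumerate}
\end{theorem}

Here is an informal description of the terms; the definitions are in Sections \ref{sec:prelim} and \ref{sec:delta}. A \emph{$\delta$-form} is a current that is locally a sum of products of piecewise smooth superforms and corner loci of piecewise linear functions \cite{GK,Mih}. We write $H^{p,q}_\delta(X)$ for the $d''$-cohomology of $\delta$-forms. It does not depend on the triangulation, whose cells may have irrational slopes.

A \emph{K\"ahler form} is locally $d'd''$ of a strictly convex piecewise linear function. Each cell of the triangulation has a star fan, and $X$ is \emph{locally Hodge--Riemann} if the numerical Chow rings of these fans satisfy the Hodge--Riemann relations. Thus part (b) is a local-to-global principle.

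The operator $N$ is the monodromy operator of \cite{Liu}, which corresponds to the eigenwave of \cite{MZ}. The operator $J$ exchanges the two kinds of differentials. By (i), each class has a $d'$-closed representative, unique up to $d'd''$-exact forms, so $J$ acts on cohomology.

In the setting of \cite{RauPH}, the Poincar\'e--Hopf number $\deg\Delta^2$ can take the place of the K\"ahler hypothesis.

\begin{theorem}\label{thm:canonical}
Let $X$ be a connected compact smooth tropical variety without points of higher sedentarity. If $\deg\Delta^2\neq0$, then the canonical class of $X$ is represented by a K\"ahler form. In particular, $X$ satisfies (i)--(iv).
\end{theorem}

For an endomorphism $\psi$, let $L(\psi)$ denote the trace side of Rau's formula, and put $H^k=\bigoplus_{p+q=k}H^{p,q}(X)$. Then
\[
\exp\Big(\sum_{m\ge1}L(\psi^m)\frac{t^m}{m}\Big)=\prod_k\det(1-t\psi^*\mid H^k)^{(-1)^{k+1}} .
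\]
Serre's argument \cite{Ser} locates the zeros and poles of this zeta function.

\begin{corollary}\label{cor:RH}
Let $X$ be a connected compact smooth tropical variety with a K\"ahler form $\omega$. Let $\psi$ be an endomorphism with $\psi^*[\omega]=c\,[\omega]$ for some $c>0$. Then $\psi^*$ is semisimple on $H^k$, and all its eigenvalues there have absolute value $c^{k/2}$.
\end{corollary}

\begin{corollary}\label{cor:formal}
Under the assumptions of Theorem \ref{thm:main}(b), the topological space $X$ is formal over $\R$.
\end{corollary}

\begin{remark}
The closest earlier result is due to Amini and Piquerez \cite{AP20}, who proved (ii)--(iv) for smooth projective tropical varieties by means of a tropical Steenbrink spectral sequence; see also \cite{Mik26}. Their method uses unimodular triangulations, which a general tropical torus or a general product of metric graphs does not have. The case of metric graphs is treated in \cite{GJR}. To our knowledge, Theorem \ref{thm:main} is new in higher dimension both for singular varieties and for K\"ahler manifolds without such triangulations.

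The finite complex in Section \ref{sec:global} is modelled on the Steenbrink complex of \cite{AP20}. The new point is to realize it inside the $\delta$-forms, using a version of Whitney forms. Its differentials and its polarization then come for free, and we obtain the K\"ahler identities as in \cite{GN}. Mikami's intersection homology \cite{Mik24} is another theory for singular tropical varieties. We have not compared it with $H_\delta$. We also prove nothing here about the intersection-theoretic side of the trace formula.
\end{remark}

\begin{remark}
Neither assumption in Theorem \ref{thm:main}(b) can be omitted. The quotient of $\R^2$ by $(x,y)\mapsto(x,y+1)$ and $(x,y)\mapsto(x+1,y+x)$ is smooth and has $h^{1,0}=1$, $h^{0,1}=2$. It has $\deg\Delta^2=0$. On the other hand, by Proposition \ref{prop:whitney}, the $\delta$-cohomology of a compactified unimodular fan is its numerical Chow ring. For the fan of Babaee and Huh \cite{BH}, this ring violates (iv).
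\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notational summary}

A \emph{tropical variety} of dimension $n$ is a Hausdorff space with charts to open subsets of spaces $Y\times\T^k$. Here $\T=\R\cup\{-\infty\}$, and $Y$ is a rational fan of pure dimension $n-k$ with positive balanced weights. Transition maps are locally $\Z$-affine, with real translation parts, and preserve weights. The variety is \emph{smooth} if all $Y$ can be chosen to be matroid fans $\Sigma_M$ with weight one. The points with an infinite coordinate have \emph{higher sedentarity}, and $X^\circ$ is the set of all other points.

The sheaf $\FF^p$ has as stalks the duals of the real framing groups $\mathbf F_p$ of the local fans, and $H^{p,q}(X)=H^q(X,\FF^p)$ \cite{IKMZ}. From now on, ``affine'' and ``piecewise linear'' allow real slopes.

A \emph{triangulation} $T$ of $X$ starts from a finite simplicial complex on a set $V=V_0\sqcup V_\infty$. A \emph{cell} is a simplex $\sigma$ that meets $V_0$. We identify it with the polyhedron
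\[
\Big\{\lambda\in\R_{\ge0}^\sigma:\ \sum_{v\in\sigma\cap V_0}\lambda_v=1\Big\},
\]
which is bounded if and only if $\sigma\subset V_0$. We ask for an identification of $X$ with the closure of the union of all cells in
\[
Z=\R^{V_0}\times(-\infty,\infty]^{V_\infty}.
\]
It should be affine on each cell, and the union of the cells should be $X^\circ$. Near a point of higher sedentarity, forgetting the infinite coordinates should be the projection $Y\times\T^k\to Y$.

A pointed simplicial fan is the special case $|V_0|=1$, without the points at infinity. All local constructions below apply to it. We use the following notation.

\bigskip
\begin{tabular}{lp{0.78\linewidth}}
$\lambda_v$ & the coordinates of $Z$, viewed as piecewise linear functions on $X^\circ$\\
$\Lk\sigma$ & the set of $u\notin\sigma$ such that $\sigma\cup u$ is a cell\\
$T\sigma$ & the tangent space of $\sigma$\\
$\Sigma_\sigma$ & the star fan of $\sigma$; near the interior of $\sigma$, we have $X\cong T\sigma\times\Sigma_\sigma$\\
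$\R[x]$ & the polynomial ring in variables $x_v$, $v\in V$\\
$x(\phi)$ & the linear form $\sum c_vx_v$ attached to $\phi=\sum c_v\lambda_v$
\end{tabular}
\bigskip

\subsection{Local rings}

The corner locus construction of \cite{AR} extends to real polyhedra and real slopes, if weights are taken in $\bigwedge^{\dim\sigma}T\sigma$, twisted by orientations \cite{Mih}. It is commutative, it kills affine functions, and it does not depend on subdivisions.

So a homogeneous $a\in\R[x]$ of degree $j$ gives a cycle $a\cdot X$ on the cells of dimension $n-j$, where $x_v$ acts as the corner locus of $\lambda_v$. Let $\deg_\sigma(a)$ be its weight on $\sigma$. We measure it in the coordinates $\lambda_v$, $v\in\sigma$, with one vertex in $V_0$ omitted. We set $\deg_\sigma(a)=0$ if $j\neq n-\dim\sigma$, or if $\sigma$ is not a cell. Then $\deg_\sigma(1)>0$ for $\dim\sigma=n$, and
\begin{align}
\deg_\sigma(x_ua)&=\deg_{\sigma\cup u}(a) &&\text{if }u\notin\sigma,\label{eq:D1}\\
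\deg_\sigma(x(f)\,a)&=0 &&\text{if $f$ is affine near the interior of $\sigma$.}\label{eq:D2}
\end{align}
In the second case we say that $f$ is \emph{affine at $\sigma$}. An example is $\sum_{v\in V_0}\lambda_v=1$.

The \emph{numerical Chow ring} at $\sigma$ is
\[
H_\sigma=\R[x]\big/\{a:\ \deg_\sigma(ab)=0\text{ for all }b\}.
\]
It is a Poincar\'e duality algebra of top degree $n-\dim\sigma$. By \eqref{eq:D1}, we have $H_{\sigma\cup u}=H_\sigma/\ann(x_u)$ for $u\in\Lk\sigma$. Using \eqref{eq:D2} to remove repeated variables, one sees that $H_\sigma$ is spanned by the monomials $\prod_{u\in\tau\setminus\sigma}x_u$ for cells $\tau\supset\sigma$. Hence, for $a$ of degree $j$,
\begin{equation}\label{eq:criterion}
a=0\text{ in }H_\sigma\iff\deg_\tau(a)=0\text{ for all cells $\tau\supset\sigma$ of dimension $n-j$.}
\end{equation}

Let $A$ be a Poincar\'e duality algebra of top degree $d$. We say that $\ell\in A^1$ \emph{satisfies HR} if, for all $j\le d/2$, the form $(-1)^j\deg(a^2\ell^{d-2j})$ is positive definite on the \emph{primitive} classes, that is, on $\ker(\ell^{d-2j+1})\subset A^j$. This implies that $\ell^{d-2j}\colon A^j\to A^{d-j}$ is bijective.

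\subsection{K\"ahler forms}

A function $\phi=\sum c_v\lambda_v$ is \emph{convex at $\sigma$} if, up to a function affine at $\sigma$, it has the form $\sum_{u\in\Lk\sigma}c_u\lambda_u$ with all $c_u\ge0$. It is \emph{strictly convex at $\sigma$} if we can take all $c_u>0$. A function on a fan is strictly convex if it is so at every cone.

\begin{definition}
A \emph{convex system} is a family of functions $\phi_v$, $v\in V_0$, such that for each cell $\sigma$ and all $v,v'\in\sigma\cap V_0$, the function $\phi_v$ is convex at $\sigma$ and $\phi_v-\phi_{v'}$ is affine at $\sigma$.

If the convexity is always strict, we call the system a \emph{K\"ahler form} $\omega$. It gives classes $\ell_\sigma=x(\phi_v)\in H^1_\sigma$. The pair $(X,\omega)$ is \emph{locally Hodge--Riemann} if $\ell_\sigma$ satisfies HR for every bounded cell $\sigma$.

Let $W$ be a triangulated variety. A \emph{complete intersection} in $W$ is a cycle $\psi_1\cdots\psi_k\cdot W$, where the $\psi_i$ are convex systems with integral slopes. It carries the induced triangulation.
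\end{definition}

\begin{lemma}\label{lem:refine}
Suppose that $X$ is glued from finitely many polytopes by affine identifications of faces. Suppose that it carries local functions which differ by affine functions, are affine on these polytopes, and are strictly convex at all faces. After adding one global piecewise linear function to all of them, they define a K\"ahler form on a triangulation of $X$.
\end{lemma}

\begin{proof}
Perform stellar subdivisions at the centroids of all faces, by decreasing dimension. At each step, subtract a small multiple of the piecewise linear function that is $1$ at the new vertices and $0$ at the old ones. This preserves strict convexity. Doing the whole procedure twice yields a simplicial complex.
\end{proof}

For instance, every tropical torus is K\"ahler, by a Voronoi decomposition, and every tropical theta divisor is a complete intersection in such a torus.

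\section{The algebra of $\delta$-forms}\label{sec:delta}

\subsection{Forms adapted to a triangulation}

Let $\EE$ be the sheaf of superforms on $Z$ \cite{Lag,JSS}. Its sections are sums $\sum g_{IK}(\lambda)\,\xi_I\eta_K$ with smooth coefficients. The symbols $\xi_v$ and $\eta_v$ anticommute and have bidegrees $(1,0)$ and $(0,1)$. Near a point with $\lambda_v=\infty$, a section must not involve $\lambda_v$, $\xi_v$ or $\eta_v$. The differentials are $d_0'=\sum\xi_v\,\partial/\partial\lambda_v$ and $d_0''=\sum\eta_v\,\partial/\partial\lambda_v$.

Give $x_v$ bidegree $(1,1)$. On $\EE[x]=\EE\otimes\R[x]$ we define
\[
d'=d_0'+\sum_vx_v\frac{\partial}{\partial\eta_v},\qquad d''=d_0''-\sum_vx_v\frac{\partial}{\partial\xi_v}.
\]
These derivations square to zero and anticommute, and $d'd''\lambda_v=x_v$.

The group $\SL_2(\R)$ acts on $\EE[x]$ by algebra automorphisms. It acts on each pair $(\xi_v,\eta_v)$ in the standard way and fixes $\lambda_v$ and $x_v$. This action preserves the span of $d'$ and $d''$. Let $J$ be the element with $J\xi_v=\eta_v$ and $J\eta_v=-\xi_v$. Then
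\[
J^{-1}d''J=d',\qquad J^{-1}d'J=-d''.
\]
Let $N\in\mathfrak{sl}_2$ be the derivation with $N\xi_v=\eta_v$ and $N\eta_v=0$. It commutes with $d''$.

Let $\EE(\sigma)$ denote the superforms on the closure of a cell $\sigma$. For $b\in\EE[x]$, we get a restriction $b_\sigma\in\EE(\sigma)\otimes H_\sigma$. In the coordinates $\lambda_1,\dots,\lambda_s$ used to measure weights on $\sigma$, put
\[
\int_\sigma g\,\xi_1\eta_1\cdots\xi_s\eta_s=\int_\sigma g\,d\lambda_1\cdots d\lambda_s ,
\]
and let forms of lower degree integrate to zero. For $b$ of compact support, set
\[
\int_Xb=\sum_\sigma\int_\sigma\deg_\sigma(b_\sigma).
\]
This integral is $\SL_2(\R)$-invariant.

\begin{lemma}\label{lem:stokes}
For $b$ of compact support, we have $\int_Xd''b=\int_Xd'b=0$.
\end{lemma}

\begin{proof}
Using $J$, it suffices to treat $d''$. We may assume $b=\alpha a$, where $\alpha\in\EE$ has bidegree $(s,s-1)$ and $a$ has degree $n-s$.

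For each cell $\tau$ of dimension $s-1$, choose $v_0\in\tau\cap V_0$. Put $\iota_u=\partial/\partial\xi_u-\partial/\partial\xi_{v_0}$ for $u\in V_0$, and $\iota_u=\partial/\partial\xi_u$ for $u\in V_\infty$. On an $s$-dimensional cell $\sigma$, the form $\alpha$ vanishes near infinity. So the usual Stokes formula gives
\begin{equation}\label{eq:stokescell}
\int_\sigma d_0''\alpha=\sum_{\tau=\sigma\setminus u}\int_\tau\iota_u\alpha .
\end{equation}
Since $\sum_{u\in V_0}x_u=0$ in $H_\tau$, the remaining part of $\int_Xd''b$ is
\[
-\sum_\tau\sum_u\deg_\tau(x_ua)\int_\tau\iota_u\alpha .
\]
If $u\in\tau$, then $\iota_u$ is the contraction with a vector tangent to $\tau$. As $\alpha|_\tau=0$ for degree reasons, such terms vanish. By \eqref{eq:D1}, the other terms cancel the sum of the expressions \eqref{eq:stokescell}, weighted by $\deg_\sigma(a)$.
\end{proof}

Smooth superforms in the charts of $X$ are locally restrictions of sections of $\EE$, because chart coordinates are locally linear combinations of the $\lambda_v$. Hence $b$ defines a current on $X$. For $b=\alpha a$, this current is $\alpha\wedge[a\cdot X]$.

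\begin{lemma}\label{lem:null}
For a section $b$ of $\EE[x]$, the following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item We have $b_\sigma=0$ for all cells $\sigma$.
\item We have $\int_Xbc=0$ for all $c\in\EE[x]$ of compact support.
\item The current of $b$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The implications (a) $\Rightarrow$ (b) $\Rightarrow$ (c) are clear. Currents carried by distinct open cells are independent. So (c) says that $\deg_\tau(b_\tau)=0$ for all $\tau$. Restricting these equations to a face $\sigma$ and using \eqref{eq:criterion}, we get (a).
\end{proof}

Let $\NN$ be the ideal of such sections. By (b) and Lemma \ref{lem:stokes}, it is stable under $d'$, $d''$ and $\SL_2(\R)$. We set
\[
\BB_T=\EE[x]/\NN .
\]
This is a sheaf of currents on $X$. By Lemma \ref{lem:stokes} and \eqref{eq:D2}, $d'$ and $d''$ are the usual differentials of currents.

By (a), $\BB_T$ is graded by the degree in $x$, and $d_0''$ acts on it. The operator $d''-d_0''$ raises this degree. Therefore:
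\begin{equation}\label{eq:reduction}
\parbox{0.8\linewidth}{if an inclusion of $x$-graded subcomplexes of $\BB_T$ is a quasi-isomorphism for $d_0''$, then it is one for $d''$.}
\end{equation}

\subsection{General $\delta$-forms}

Let $T'$ subdivide $T$ over an open subset of $X^\circ$. Write each $\lambda_v$ as a linear combination of the $\lambda'_u$, and make the same substitution for $\xi$, $\eta$ and $x$. This respects products and differentials. It does not change currents, since corner loci do not depend on subdivisions. Thus $\BB_T\subset\BB_{T'}$.

\begin{definition}
A \emph{$\delta$-form} is a current which, near each $y\in X^\circ$, belongs to $\BB_\Sigma$ for some simplicial fan $\Sigma$ subdividing the local cone at $y$. Near a point of higher sedentarity, it must be the pullback of such a current under $Y\times\T^k\to Y$. We denote the sheaf of $\delta$-forms by $\BB$, and put
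\[
H^{p,q}_\delta(X)=H^q(\BB^{p,\bullet}(X),d'').
\]
\end{definition}

We have $\BB_T\subset\BB$. Indeed, near a point with $\lambda_v=\infty$, the function $\lambda_v$ is an affine function plus a pullback from $Y$. So the stalk of $\BB_T$ there is the stalk for the induced triangulation of $Y$. For the same reason, statements about stalks need only be checked on $X^\circ$. Both $\BB_T$ and $\BB$ are fine sheaves.

A K\"ahler form gives a section $\omega$ of $\BB_T^{1,1}$, equal to $x(\phi_v)$ on the open set $\{\lambda_v>0\}$. It is closed for $d'$ and $d''$, it is $\SL_2(\R)$-invariant, and $\omega_\sigma=\ell_\sigma$.

\section{The local side}

In this section, we prove the following two statements.

\begin{proposition}\label{prop:local}
The inclusion $\BB_T\subset\BB$ is a quasi-isomorphism of complexes of sheaves for $d''$. If $X$ is smooth, both $\BB_T^{p,\bullet}$ and $\BB^{p,\bullet}$ are resolutions of $\FF^p$.
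\end{proposition}

\begin{proposition}\label{prop:HRlocal}
Let $\Sigma$ be a simplicial fan, not necessarily rational, with the same support as a matroid fan $\Sigma_M$. If $\phi$ is strictly convex on $\Sigma$, then $x(\phi)$ satisfies HR in $H_\tau$ for every cone $\tau$.
\end{proposition}

\subsection{The local complex}

For a balanced simplicial fan $\Sigma$, let $G(\Sigma)$ be the subalgebra of $\BB_\Sigma$ generated by the $\xi_u$ and $x_u$. Write $\xi_\tau$ for the product of the $\xi_u$ over the rays $u$ of $\tau$. Then
\[
G(\Sigma)=\bigoplus_{\tau\in\Sigma}\xi_\tau H_\tau,\qquad d''\xi_u=-x_u .
\]
The sum is direct, as one sees by restricting a relation to a minimal cone occurring in it.

\begin{lemma}\label{lem:poincare}
Let $y$ be an interior point of a cell $\sigma$. The subalgebra $G_y\subset\BB_{T,y}$ generated by the $\xi_v$ and $x_v$ is isomorphic to $\bigwedge^\bullet T^*\sigma\otimes G(\Sigma_\sigma)$, with zero differential on the first factor. Its inclusion in $\BB_{T,y}$ is a quasi-isomorphism.
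\end{lemma}

\begin{proof}
Choose affine functions $z_i$ near $y$ that restrict to coordinates on $\sigma$. The forms $d'z_i$ are $d''$-closed by \eqref{eq:D2}. Together with the $\xi_u$ and $x_u$ for $u\in\Lk\sigma$, they generate $G_y$. This gives the first claim.

Apply the radial homotopy of the Poincar\'e lemma, centred at $y$, to the variables $\lambda$ and $\eta$. It commutes with restriction to the cells through $y$, so it acts on $\BB_{T,y}$. It contracts $(\BB_{T,y},d_0'')$ onto $G_y$. Now use \eqref{eq:reduction}.
\end{proof}

\subsection{Subdivisions}

\begin{lemma}\label{lem:subdivision}
If $\Sigma'$ is a simplicial subdivision of a balanced simplicial fan $\Sigma$, then $G(\Sigma)\to G(\Sigma')$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
We start with an \emph{edge subdivision}, which inserts a ray $m$ in the interior of a two-dimensional cone with rays $a,b$. Primes refer to $\Sigma'$. After rescaling, we have $x_a=x_a'+x_m$ and $x_b=x_b'+x_m$, and likewise for $\xi$.

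Filter both complexes by the number of factors $\xi_u$ with $u\ne a,b,m$. The graded pieces are indexed by the cones $\rho$ containing none of $a,b,m$. If $\rho\cup\{a,b\}$ is not a cone, the two pieces agree. Otherwise we pass to the star of $\rho$. Dropping $\rho$ from the notation, we must compare the complexes
\[
H_{ab}\to H_a\oplus H_b\to H
\qquad\text{and}\qquad
H'_{am}\oplus H'_{bm}\to H'_a\oplus H'_b\oplus H'_m\to H' .
\]

Let $r$ be a polynomial in the variables of $\Sigma$. Then $\deg'(r)=\deg(r)$. Also $\deg'(x_mr)=0$, because $\lambda_m$ vanishes on any one-dimensional cycle carried by the rays of $\Sigma$. The relation $x_a'x_b'=0$ reads
\[
x_m^2=(x_a+x_b)x_m-x_ax_b ,
\]
and gives $\deg'(x_m^2r)=-\deg_{ab}(r)$. These rules determine all degree maps for $\Sigma'$. With $R=H_{ab}$, they yield
\[
H'_a=H_a,\quad H'_b=H_b,\quad H'_{am}=H'_{bm}=R,\quad H'_m=R\oplus x_a'R,\quad H'=H\oplus x_mR .
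\]

So the first complex injects into the second. The quotient is represented by $\xi_a'\xi_mR$, $\xi_mH'_m$ and $x_mR$. In it we have $\xi_a'x_mr=\xi_a'x_br\equiv-\xi_mx_br$. Hence, up to signs, the quotient is
\[
R\xrightarrow{\ x_a'+x_b\ }H'_m\xrightarrow{\ x_m\ }H'/H .
\]
We have $H'_m=R\oplus(x_a'+x_b)R$. The first map is an isomorphism onto the second summand, and the second map is an isomorphism on the first summand. So the quotient is acyclic.

Now let $\Sigma'$ be arbitrary. Given a linear function $f$, we can successively subdivide each edge on which $f$ changes sign, at the zero of $f$. Afterwards $f$ has constant sign on every cone. Doing so for all equations of the cones of $\Sigma'$, we find an iterated edge subdivision $\Sigma''$ of $\Sigma$ refining $\Sigma'$. In the same way, there is an iterated edge subdivision $\Sigma'''$ of $\Sigma'$ refining $\Sigma''$. In the sequence
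\[
G(\Sigma)\to G(\Sigma')\to G(\Sigma'')\to G(\Sigma'''),
\]
both composites of two consecutive arrows are quasi-isomorphisms. Hence so is each arrow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $y$ be an interior point of $\sigma$. Let $\Sigma$ be the product of $\Sigma_\sigma$ with the fan of orthants in $T\sigma$. For a line divided into two rays, $G$ has the basis $1,\xi_+,\xi_-,x$, and its cohomology has the basis $1,\xi_+-\xi_-$. By the K\"unneth formula, $G_y\to G(\Sigma)$ is a quasi-isomorphism. The stalk $\BB_y$ is the filtered union of the $\BB_{\Sigma',y}$ over all simplicial subdivisions $\Sigma'$ of $\Sigma$. So the first claim follows from Lemmas \ref{lem:poincare} and \ref{lem:subdivision}.

If $X$ is smooth, we may therefore compute the cohomology of $\BB_y$ with the fine subdivision of a matroid fan. For this fan, the $H_\tau$ are the Chow rings of the star fans, by Poincar\'e duality \cite{AHK}. The tropical Deligne resolution \cite{AP20,AP24} (see also \cite{BDF}) states that
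\[
0\to\FF^p_y\to\bigoplus_{\dim\tau=p}H^0_\tau\to\bigoplus_{\dim\tau=p-1}H^1_\tau\to\dots\to H^p_{\{0\}}\to0
\]
is exact. The first map takes the coefficients of a form with respect to the $\xi_\tau$, and the others are signed multiplications by the $x_u$. This says that $\FF^p_y\to G^{p,\bullet}$ is a quasi-isomorphism.
\end{proof}

\subsection{Matroid fans and complete intersections}

We recall the \emph{coarse subdivision} of $\Sigma_M$ \cite{AK}. It is a subfan of the normal fan of the matroid polytope. The local cone at a point $y$ is again a matroid fan, for a matroid $M_y$. The dimension of its lineality space is the number of components of $M_y$ minus one \cite{FR}. This is also the dimension of the open coarse cone containing $y$. Thus the open coarse cones are the connected components of the loci where the lineality dimension is constant. In particular, they depend only on the support, and every fan with this support refines the coarse subdivision.

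\begin{proof}[Proof of Proposition \ref{prop:HRlocal}]
For rational $\Sigma$, this is \cite{AHK} together with \cite[Theorem 1.6]{ADH}. We reduce to this case by a deformation.

Move each ray generator of $\Sigma$ inside the open coarse cone containing it, and keep the values of $\phi$ on the generators. For parameters $t$ in a small ball, we obtain simplicial fans $\Sigma_t$ with the same support and combinatorial type, and strictly convex functions $\phi_t$. The degree maps depend continuously on $t$. Since the coarse cones are rational, some $\Sigma_t$ is rational.

We claim that $\dim H^j_\tau$ does not depend on $t$. Let $y$ be an interior point of $\tau$. The local cone at $y$ does not depend on $t$. By Lemma \ref{lem:poincare} and Proposition \ref{prop:local}, the Euler characteristic of $G_y^{p,\bullet}$ is $\dim\FF^p_y$. This equation expresses $\dim H^p_\tau$ through $\dim\FF^p_y$, the numbers $\dim H^j_\tau$ for $j<p$, and the numbers $\dim H^j_\rho$ for $\rho\supsetneq\tau$. The claim follows by induction.

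We now prove HR for all $t$, by descending induction on $\tau$, using the argument of McMullen \cite{McM}. The case of maximal cones is clear. Let $d$ be the top degree of $H_\tau$, and write $\ell=x(\phi_t)=\sum_{u\in\Lk\tau}c_ux_u$ with $c_u>0$. Suppose that $a\in H^j_\tau$, $2j<d$, and $a\ell^{d-2j}=0$. Then $a$ is primitive in each $H_{\tau\cup u}$, and
\[
0=\deg_\tau(a^2\ell^{d-2j})=\sum_uc_u\deg_{\tau\cup u}(a^2\ell^{d-1-2j}).
\]
By induction, $ax_u=0$ for all $u$, and so $a=0$.

Hence, for $2j\le d$, the form $\deg_\tau(ab\,\ell^{d-2j})$ on polynomials of degree $j$ has the constant rank $\dim H^j_\tau$. Its signature is therefore constant as well. By the Lefschetz decomposition, HR is a condition on these signatures. It holds for rational $t$, so it holds for all $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(c)]
In the smooth case, apply Proposition \ref{prop:HRlocal} to the star fans of the vertices in $V_0$.

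Next let $X=\psi_1\cdots\psi_k\cdot W$ with $W$ smooth, and let $\sigma$ be a cell of $X$ containing $v\in V_0$. By construction,
\[
H_\sigma(X)=H_\sigma(W)/\ann\big(x(\psi_1)\cdots x(\psi_k)\big).
\]
The strictly convex functions on the star fan of $v$ in $W$ give an open convex cone $K\subset H^1_\sigma(W)$. It contains $\ell_\sigma$, all its elements satisfy HR, and its closure contains the $x(\psi_i)$.

We use the descent lemma \cite{CKS,Cat}. It states that if all elements of an open convex cone $K\subset A^1$ satisfy HR, and if $\psi\in\overline K$ is non-zero, then they also satisfy HR in $A/\ann(\psi)$, with degree map $a\mapsto\deg(\psi a)$. Applying it $k$ times proves the claim.
\end{proof}

\section{The global side}\label{sec:global}

\subsection{Whitney forms}

Let $a,b$ be commuting parameters, and put $\theta_v=a\xi_v+b\eta_v$. For a bounded cell with ordered vertices $\sigma=(v_0,\dots,v_s)$, we define
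\[
W_\sigma=\sum_{i=0}^s(-1)^i\lambda_{v_i}\,\theta_{v_0}\cdots\widehat{\theta_{v_i}}\cdots\theta_{v_s}=\sum_{p=0}^sa^pb^{s-p}\,W_{\sigma,p}.
\]
The form $W_{\sigma,p}$ has bidegree $(p,s-p)$. It vanishes on every cell that does not contain $\sigma$, and $W_\sigma|_\sigma=\theta_{v_1}\cdots\theta_{v_s}$. It follows that the product $W_{\sigma,p}h\in\BB_T(X)$ depends only on the class of $h\in\R[x]$ in $H_\sigma$, and that the sum
\[
S=\bigoplus_{\sigma\text{ bounded}}\ \bigoplus_{p=0}^{\dim\sigma}W_{\sigma,p}H_\sigma\ \subset\ \BB_T(X)
\]
is direct. The space $S$ is finite-dimensional and stable under $\SL_2(\R)$.

\begin{proposition}\label{prop:whitney}
The space $S$ is stable under $d'$ and $d''$, and $S\subset\BB_T(X)$ is a quasi-isomorphism for $d''$. For $s=\dim\sigma$, we have
\begin{equation}\label{eq:pairing}
\int_XW_{\sigma,p}h\cdot J(W_{\sigma',p'}h')=
\begin{cases}
\dfrac{(-1)^{s(s-1)/2}}{p!\,(s-p)!}\,\deg_\sigma(hh') & \text{if }(\sigma,p)=(\sigma',p'),\\[2mm]
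0&\text{otherwise.}
\end{cases}
\end{equation}
\end{proposition}

Let us first record what this gives for arbitrary $X$.

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
By Propositions \ref{prop:local} and \ref{prop:whitney}, the complex $S$ computes $H_\delta(X)$. The integration pairing on $S$ is perfect by \eqref{eq:pairing}. By Lemma \ref{lem:stokes}, it induces a perfect pairing on cohomology.

If $X$ is smooth, then $\BB^{p,\bullet}$ is a fine resolution of $\FF^p$. So are the smooth superforms \cite{JSS}. Their inclusion in $\BB$ therefore identifies $H^{p,q}(X)$ with $H^{p,q}_\delta(X)$. This identification respects products, integration and $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:whitney}]
\emph{Step 1: the differentials.} Put $\theta_\sigma=\theta_{v_0}\cdots\theta_{v_s}$. For $v\in V_0$, we have $W_{v\sigma}=\lambda_v\theta_\sigma-\theta_vW_\sigma$. This vanishes in $\BB_T$ unless $v\in\Lk\sigma$. Since $\sum_{v\in V_0}\lambda_v=1$ and $\sum_{v\in V_0}\theta_v=0$, we get $\theta_\sigma=\sum_{v\in V_0}W_{v\sigma}$. Now $d_0''W_\sigma=\partial\theta_\sigma/\partial b$ and $d''\theta_v=-ax_v$. With $W_\emptyset=0$, this gives
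\[
d''W_\sigma=\frac{\partial}{\partial b}\sum_{v\in V_0}W_{v\sigma}\;+\;a\sum_{i=0}^s(-1)^ix_{v_i}W_{\sigma\setminus v_i}.
\]
So $S$ is stable under $d_0''$ and $d''$. Using $J$, it is stable under $d'$ as well.

\emph{Step 2: the pairing.} A cell $\tau$ contributes to \eqref{eq:pairing} only if it contains $\sigma$ and $\sigma'$ and satisfies $2\dim\tau=\dim\sigma+\dim\sigma'$. This forces $\tau=\sigma=\sigma'$.

On $\sigma$, the form $W_{\sigma,p}$ is a sum of $\binom sp$ monomials $\mu$, each containing exactly one of $\xi_{v_i},\eta_{v_i}$ for $i=1,\dots,s$. For two such monomials, $\mu\cdot J\mu'$ vanishes unless $\mu=\mu'$, and
\[
\mu\cdot J\mu=(-1)^{s(s-1)/2}\prod_{i=1}^s\xi_{v_i}\eta_{v_i}.
\]
The simplex has volume $1/s!$, and \eqref{eq:pairing} follows.

\emph{Step 3: reduction to a single cell.} By \eqref{eq:reduction}, we may work with $d_0''$. Filter $\BB_T(X)$ by the subcomplexes $B_s$ of those $c$ with $c_\tau=0$ whenever $\dim\tau<s$. Let $\EE(\sigma,\partial\sigma)$ consist of the forms on $\sigma$ whose restrictions to all smaller cells vanish. We claim that restriction gives an isomorphism
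\[
B_s/B_{s+1}\cong\bigoplus_{\dim\sigma=s}\EE(\sigma,\partial\sigma)\otimes H_\sigma .
\]

Only surjectivity needs an argument. Let $\alpha\in\EE(\sigma,\partial\sigma)$, and put $t=\sum_{v\in\sigma\cap V_0}\lambda_v$. For each $v\in\sigma\cap V_0$, substitute $\lambda_v/t$, $d_0'(\lambda_v/t)$ and $d_0''(\lambda_v/t)$ for $\lambda_v$, $\xi_v$ and $\eta_v$ in $\alpha$. Then multiply by a smooth function of $t$ that equals $1$ at $t=1$ and vanishes for $t\le1/2$. The result extends $\alpha$ and vanishes on all cells not containing $\sigma$. This proves the claim.

It remains to show that the $d_0''$-cohomology of $\EE(\sigma,\partial\sigma)$ is zero if $\sigma$ is unbounded, and has the basis $W_{\sigma,0},\dots,W_{\sigma,s}$ if $\sigma$ is bounded.

\emph{Step 4: unbounded cells.} Let $v\in\sigma\cap V_\infty$. The complex is the direct sum of the forms not containing $\xi_v$ and the multiples of $\xi_v$. Forms of the first kind restrict to zero on $\lambda_v=0$. Integration in $\lambda_v$ starting from $0$ is a contracting homotopy for them. Forms of the second kind vanish near $\lambda_v=\infty$. For them we integrate starting from $\infty$. Both homotopies preserve all boundary conditions.

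\emph{Step 5: bounded cells.} The case $s=0$ is trivial. For $s>0$, let $\tau=\sigma\setminus v_0$, and let $C$ be the complex of forms on $\sigma$ that vanish on all facets containing $v_0$. The extension from Step 3 gives an exact sequence
\[
0\to\EE(\sigma,\partial\sigma)\to C\to\EE(\tau,\partial\tau)\to0 .
\]
The radial homotopy centred at $v_0$ contracts $C$ onto its constant forms of bidegree $(p,0)$. These are the multiples of $\xi_{v_1}\cdots\xi_{v_s}$. By induction on $s$, the cohomology of $\EE(\sigma,\partial\sigma)$ is one-dimensional in each bidegree $(p,s-p)$ with $0\le p\le s$, and zero elsewhere.

On $\sigma$, the form $W_{\sigma,p}$ has constant coefficients, so it is closed. Suppose that it equals $d_0''\beta$ with $\beta\in\EE(\sigma,\partial\sigma)$. Apply \eqref{eq:stokescell} to $\beta\cdot JW_{\sigma,p}$. Both factors vanish on each facet and $\iota_u$ is a derivation, so all boundary terms vanish. Thus $\int_\sigma W_{\sigma,p}\cdot JW_{\sigma,p}=0$, contradicting Step 2.
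\end{proof}

\subsection{The K\"ahler identities}

We use the following standard fact.

\begin{lemma}\label{lem:transfer}
Let $A\subset B$ be bounded double complexes such that the inclusion is a quasi-isomorphism for both differentials. Then statement (i) of Theorem \ref{thm:main}(b) holds for $A$ if and only if it holds for $B$.
\end{lemma}

\begin{proof}
The quotient $C=B/A$ is acyclic for both differentials. We first show that any $c\in C^{p,q}$ with $d'c=d''c=0$ is $d'd''$-exact. Write $c=d''c_1$. By induction on $q$, we have $d'c_1=d'd''c_2$. Then $c_1-d''c_2=d'c_3$, and so $c=d''d'c_3$. Applying this to $d''c$, we also see that $d'd''c=0$ implies $c\in d'C+d''C$.

Assume (i) for $A$, and let $\alpha\in B$ be $d'$-closed and $d''$-exact. By the first fact, we can subtract a $d'd''$-exact element to get $\alpha\in A$. It is $d''$-exact in $A$, so it is $d'd''$-exact.

Conversely, let $\alpha\in A$ be equal to $d'd''\beta$ with $\beta\in B$. By the second fact, we can change $\beta$ by an element of $d'B+d''B$ to get $\beta\in A$.
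\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Let $L$ be multiplication by $\omega$. It maps $W_{\sigma,p}h$ to $W_{\sigma,p}\ell_\sigma h$. So it acts on $S$, commuting with $d'$, $d''$ and $\SL_2(\R)$.

For $h\in H^j_\sigma$, the element $W_{\sigma,p}h$ has total degree $k=s+2j$. We have $n-k=(n-s)-2j$ and
\[
\epsilon_k:=(-1)^{k(k-1)/2}=(-1)^{s(s-1)/2+j}.
\]
Hence the local hypothesis and \eqref{eq:pairing} imply two things. First, $L^{n-k}\colon S^k\to S^{2n-k}$ is bijective for $k\le n$. Second, the form
\begin{equation}\label{eq:Q}
\epsilon_k\int_X\alpha\cdot J\beta\cdot\omega^{n-k}
\end{equation}
is symmetric and positive definite on the primitive elements of $S^k$.

So $L$ belongs to a second action of $\SL_2(\R)$ on $S$, which commutes with the first and gives $S^k$ the weight $k-n$. Let $\Lambda$ be its lowering operator. Let $w$ be its Weyl element, which acts for primitive $\alpha\in S^k$ by
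\[
w(L^j\alpha)=(-1)^j\frac{j!}{(n-k-j)!}\,L^{n-k-j}\alpha .
\]
On $S^m$, put $*=\epsilon_mJw$. By \eqref{eq:Q}, the formula $\langle\alpha,\beta\rangle=\int_X\alpha\cdot*\beta$ defines an inner product on $S$.

By Lemma \ref{lem:stokes}, the adjoint of $d''\colon S^m\to S^{m+1}$ is $(-1)^{m+1}*^{-1}d''*$. Since $\epsilon_m\epsilon_{m+1}=(-1)^m$, this equals $-w^{-1}d'w$. The operator $d'$ commutes with $L$ and has weight one. It is thus the highest weight vector of a two-dimensional subrepresentation of $\operatorname{End}(S)$, and $w^{-1}d'w=[\Lambda,d']$. Arguing in the same way for the adjoint of $d'$, we obtain
\[
d''^*=-[\Lambda,d'],\qquad d'^*=[\Lambda,d''].
\]

The rest is as for K\"ahler manifolds. These identities show that $d'$ anticommutes with $d''^*$, and $d''$ with $d'^*$. The equation $[\Lambda,d'd''+d''d']=0$ shows that the Laplacians of $d'$ and $d''$ are equal; call this operator $\Box$. Finally $[L,d''^*]=-d'$, so $\Box$ commutes with $L$.

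The space $\mathcal H=\ker\Box$ is bigraded and maps isomorphically to $H_\delta(X)$. It is stable under $L$. It is also the common kernel of $d'$, $d''$, $[\Lambda,d']$ and $[\Lambda,d'']$, so it is stable under the first action of $\SL_2(\R)$. For that action, $\mathcal H^{p,q}$ has weight $p-q$ and $N$ is the lowering operator. This proves (ii).

The map $L^{n-k}$ is injective on $\mathcal H^k$, and hence bijective by Poincar\'e duality. This proves (iii). A primitive cohomology class has a primitive harmonic representative, so (iv) follows from \eqref{eq:Q}.

Let $\alpha\in S$ be $d'$-closed and $d''$-exact. It is orthogonal to $\mathcal H$, so $\alpha=d''d''^*\Box^{-1}\alpha$ and $\alpha=d'd'^*\Box^{-1}\alpha$. Substituting one equation into the other shows that $\alpha$ is $d'd''$-exact. Thus (i) holds for $S$.

The inclusion $S\subset\BB(X)$ is a quasi-isomorphism for $d''$, and also for $d'$ by means of $J$. If $X$ is smooth, the same is true for the inclusion of smooth superforms in $\BB(X)$. So Lemma \ref{lem:transfer} gives (i).
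\end{proof}

\subsection{Eigenvalues and formality}

\begin{proof}[Proof of Corollary \ref{cor:RH}]
Pullback of superforms commutes with $N$ and preserves bidegrees. Hence $\psi^*$ commutes with the first action of $\SL_2(\R)$ on cohomology, and in particular with $J$. The space $H^{n,n}(X)$ is spanned by $\omega^n$, so $\psi^*$ acts on it by $c^n$. Therefore $\psi^*$ preserves the primitive part of $H^k$ and multiplies the positive definite form \eqref{eq:Q} by $c^k$. By the Lefschetz decomposition, $c^{-k/2}\psi^*$ preserves an inner product on $H^k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:formal}]
The algebra $\BB_T^{0,\bullet}(X)$ is a piecewise smooth de Rham algebra of $X$. Let $K$ be its subalgebra of $d'$-closed forms. There are no non-zero $d'd''$-exact forms of bidegree $(0,q)$. By (i), we conclude that $d''K=0$ and that $K$ injects into cohomology. It also surjects, since it contains $\mathcal H^{0,\bullet}$. So the de Rham algebra is quasi-isomorphic to a subalgebra with zero differential.
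\end{proof}

\section{The canonical class}

In this section, we prove Theorem \ref{thm:canonical}. The plan is to show that the coarse subdivisions of the local cones cut $X$ into polytopes, and that the canonical class is strictly convex for this decomposition.

\subsection{Affine manifolds with a vertex}

\begin{lemma}\label{lem:polytope}
Let $P$ be a compact connected Hausdorff space with charts to open subsets of $n$-dimensional rational polyhedral cones in $\R^n$, and with $\Z$-affine transition maps. Assume that $P$ has a \emph{vertex}, that is, a point with pointed tangent cone. Then $P$ is isomorphic to a polytope.
\end{lemma}

\begin{proof}
Let $\widetilde P$ be the universal cover, with its developing map to $\R^n$, and let $v\in\widetilde P$ be a vertex. Choose an affine function $h$ with integral slopes that has a strict local minimum $h(v)=0$. Let $C_c$ be the connected component of $\{h\le c\}$ containing $v$.

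We use the local-to-global principle of \cite{BK} in the following form. If a map from a compact connected Hausdorff space to $\R^n$ is locally a homeomorphism onto convex sets, then it is a homeomorphism onto a convex set. So whenever $C_c$ is compact, it is convex, and $v$ is the only local minimum of $h$ in it.

\emph{Step 1: uniform descent.} Cover $P$ by finitely many polytopes lying in charts. At each vertex $y$ of each of them, fix integral generators $u$ of the tangent cone of $P$. Choose $\varepsilon>0$ such that all the segments $y+[0,\varepsilon]u$ lie in the charts. Lift these data to $\widetilde P$, together with a path metric on $P$.

From any point, we can move inside a lifted polytope to a vertex $y$ at which $h$ is minimal on that polytope. If $y$ is not a local minimum of $h$, then some generator satisfies $dh(u)<0$. By integrality, $dh(u)\le-1$, so moving along $u$ lowers $h$ by at least $\varepsilon$. The whole move has length at most some constant $D$. Thus, if $C_c$ is compact, it lies within distance $(c/\varepsilon+1)D$ of $v$.

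\emph{Step 2: all $C_c$ are compact.} This is true for small $c>0$. Suppose that the supremum $c^*$ of such $c$ is finite, and put $\Omega=\bigcup_{c<c^*}C_c$. This is a connected component of $\{h<c^*\}$. By Step 1, its closure $\overline\Omega$ is compact.

Let $U$ be a convex neighbourhood of a point of $\overline\Omega$. The set $U\cap\{h<c^*\}$ is convex and meets $\Omega$, so it lies in $\Omega$. It is dense in $U\cap\{h\le c^*\}$. Hence $\overline\Omega$ is open in $\{h\le c^*\}$.

We can therefore choose a compact neighbourhood $Q$ of $\overline\Omega$ such that $h>c^*$ on the frontier of $Q$. Then $C_c\subset Q$ for $c$ slightly larger than $c^*$, a contradiction.

\emph{Step 3: $\widetilde P$ is bounded.} By Step 2, the space $\widetilde P=\bigcup_cC_c$ is a closed convex subset of $\R^n$, and $h\ge0$ is proper on it. Consider the volume of the Macbeath region,
\[
\mu(y)=\vol\big(\widetilde P\cap(2y-\widetilde P)\big)\le\vol\big(\widetilde P\cap\{h\le2h(y)\}\big).
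\]
This function is locally bounded. It is invariant under deck transformations, since they preserve volume. As $P$ is compact, $\mu$ is bounded.

If $\widetilde P$ were unbounded, it would contain $U+\R_{\ge0}u$ for a ball $U$ with centre $y_0$ and some $u\neq0$. Then $\mu(y_0+tu)\ge\vol(U+[0,2t]u)$ would tend to infinity. So $\widetilde P$ is compact, and hence a polytope. Every deck transformation fixes its centroid, so $P=\widetilde P$.
\end{proof}

\subsection{Strict convexity}

\begin{proof}[Proof of Theorem \ref{thm:canonical}]
By \cite[Theorem 1.1]{RauPH}, a point $y$ has multiplicity $(-1)^n\beta(M_y)$ in $\Delta^2$, where $M_y$ is the local matroid. The beta invariant of a disconnected matroid vanishes \cite{Cra}. So some $M_y$ is connected, and the local cone at this point has no lineality.

Call the connected components of the loci of constant lineality dimension the \emph{strata} of $X$. Let $\widehat X$ be the space of pairs $(y,\theta)$, where $\theta$ is a maximal coarse cone of the local cone at $y$. The cones $\theta$ serve as charts for $\widehat X$. The map $\widehat X\to X$ is finite and proper, and it is a covering over each stratum. Some component $P$ of $\widehat X$ has a vertex, and is thus a polytope by Lemma \ref{lem:polytope}.

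Suppose that the image of another component $P'$ meets that of $P$ at a point $y$. Let $F$ be a face of $P$ whose interior contains a preimage of $y$. Join this preimage to a vertex of $F$ by a segment. The image of the segment stays in one stratum until its endpoint, and near that endpoint it is a segment in a chart. So it lifts to $P'$, and the lift ends at a vertex. Hence $P'$ is a polytope too. Since $X$ is connected, all components of $\widehat X$ are polytopes.

Each open face covers a stratum. The deck transformations of this covering are affine and fix the centroid, so the covering is a bijection. Thus $X$ is glued from polytopes, whose tangent cones are the coarse cones.

On $\Sigma_M$, consider the support function of the matroid polytope,
\[
\kappa(z)=\max_{B\text{ basis}}\ \sum_{i\in B}(z_0-z_i).
\]
It is linear on the coarse cones and strictly convex at each of them. Up to a linear function, its value on the ray of a flat $F$ is $\rk F$. Suppose that a codimension one cone of the fine subdivision lies in $m$ facets. These correspond to the flats $F^1,\dots,F^m$ in an interval $G\supsetneq H$ of length two. The weight of $\kappa\cdot\Sigma_M$ on this cone is
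\[
\sum_{i=1}^m\rk F^i-\rk G-(m-1)\rk H=m-2 .
\]
So $\kappa\cdot\Sigma_M$ is the canonical divisor, which does not depend on the chart.

If $g$ is the difference of the functions $\kappa$ from two charts, it follows that $d''d'g=0$. By Proposition \ref{prop:local}, $d'g$ is a section of $\FF^1$, so $g$ is locally affine. Lemma \ref{lem:refine} now gives a K\"ahler form that differs from the canonical divisor by a $d'd''$-exact form. The last statement follows from Theorem \ref{thm:main}.
\end{proof}

\end{document}
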